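\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{ntt}{Notation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[A trichotomy for distortion]{Every Banach space contains $\ell_1$, an asymptotic $c_0$ subspace or an arbitrarily distortable subspace}
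\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46B03, 46B06, 46B20, 46B45}
\keywords{Distortion, bounded distortion, asymptotic $\ell_p$ spaces, cotype, saturation under constraints}

\begin{abstract}
A Banach space has bounded distortion if there is a common bound
for the distortion of all of its subspaces. V. Milman and N.
Tomczak-Jaegermann showed that such a space contains an asymptotic
$\ell_p$ subspace, for some $1\leqslant p\leqslant\infty$. We
prove that the values $1<p<\infty$ never occur and that $p=1$
occurs only when the space contains $\ell_1$. Thus every infinite
dimensional Banach space contains $\ell_1$, an asymptotic $c_0$
subspace or an arbitrarily distortable subspace. In particular, a
space of finite cotype which does not contain $\ell_1$ has an
arbitrarily distortable subspace. We also show that every
superreflexive space with an unconditional basis is itself
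arbitrarily distortable. The distorting norms are obtained by
imposing on the dual ball constraints which compare weights with
supports and resemble those in the method of saturation under constraints.
\end{abstract}

\maketitle

\section*{Introduction}

The problem of bounded distortion is to determine the Banach
spaces which have no arbitrarily distortable subspace. For an
equivalent norm $\tn{\cdot}$ on a Banach space $X$ and an infinite
dimensional subspace $Y$ of $X$, set
\[
d(Y,\tn{\cdot}) = \sup\big\{\tn{x}/\tn{y}:\ x,y\in Y,\ \|x\|=\|y\|=1\big\}.
\]
The space $X$ is $\lambda$-distortable if it has an equivalent
norm with $d(Y,\tn{\cdot})\geqslant\lambda$ for all such $Y$. It
is distortable if this holds for some $\lambda>1$, and arbitrarily
distortable if it holds for all $\lambda$. R. C. James \cite{J}
proved that $c_0$ and $\ell_1$ are not distortable. The first
arbitrarily distortable space is due to Th. Schlumprecht
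\cite{S}. With its help, E. Odell and Th. Schlumprecht \cite{OS}
showed that $\ell_p$, $1<p<\infty$, is arbitrarily distortable.

Three general theorems are known. V. Milman and N.
Tomczak-Jaegermann \cite{MT} proved that a space with no
arbitrarily distortable subspace contains an asymptotic $\ell_p$
subspace, for some $1\leqslant p<\infty$, or an asymptotic $c_0$
subspace. B. Maurey \cite{M} found an arbitrarily distortable
subspace in every space which has an unconditional basis and does
not contain $\ell_1^n$ uniformly. N. Tomczak-Jaegermann \cite{TJ}
removed the unconditional basis, so the conclusion holds in every
space of non-trivial type. These results leave undecided the
asymptotic $\ell_1$ spaces and, for $1<p<\infty$, the asymptotic
$\ell_p$ spaces which contain $\ell_1^n$ uniformly. The first
class has been studied extensively. Many mixed Tsirelson spaces
are arbitrarily distortable \cite{AD}, \cite{AO}, whereas a
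natural family of renormings fails to arbitrarily distort any
subspace of Tsirelson space \cite{OT}. Necessary conditions for an
asymptotic $\ell_1$ space to have bounded distortion were found by
E. Odell, N. Tomczak-Jaegermann and R. Wagner \cite{OTW} and by A.
Pelczar \cite{P}. A recent account of the subject is given in the
introduction of \cite{FL}.

Here we settle the problem for all finite $p$.

\begin{thmA}
Every infinite dimensional Banach space has an infinite
dimensional closed subspace $Y$ with one of the following
properties.
\begin{enumerate}
\item[(i)] $Y$ is isomorphic to $\ell_1$.
\item[(ii)] $Y$ has an unconditional asymptotic $c_0$ basis.
\item[(iii)] $Y$ is arbitrarily distortable.
\end{enumerate}
\end{thmA}

The spaces $\ell_1$, $c_0$ and $\ell_2$ show that none of the
alternatives can be omitted. It follows from Theorem A that every
asymptotic $\ell_p$ space, $1\leqslant p<\infty$, which does not
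contain $\ell_1$ has an arbitrarily distortable subspace. It also
follows that the theorem of Maurey and Tomczak-Jaegermann extends
from type to cotype, with $\ell_1$ as the only obstruction. In the
setting of Maurey's theorem, our method does not need to pass to a
subspace.

\begin{thmB}
Every infinite dimensional Banach space which has an unconditional
basis and does not contain $\ell_1^n$ uniformly is arbitrarily
distortable.
\end{thmB}

This applies to $L_p[0,1]$, $1<p<\infty$, and hence to the
reflexive subspaces of $L_1[0,1]$.

The proofs have features in common with saturation under constraints.
The method originates in the work of Odell and Schlumprecht
\cite{OS1}, \cite{OS2}, and it was developed by S. A. Argyros and
P. Motakis \cite{AM} to construct a reflexive space with the
hereditary invariant subspace property. Two ideas from
\cite{AM} have counterparts here. One is the constraint itself: functionals are combined
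only along very fast growing sequences, where the size of each
term is large compared with the support of the preceding one. The
other, which we adapt, is the way in which the constraint is tested, by rescaled
special convex combinations, which neutralize the functionals with
large coefficients, and then by combinations of the same kind
built on rapidly increasing sequences. The latter sequences go
back to \cite{S} and \cite{GM}.

In \cite{AM} the constraint is used to generate a norm. In our
case the space is given, and we use a similar comparison of sizes with supports to sort the
functionals that it already has. Given a functional $f$, a
coordinate $l$ and a position $t$, we measure by an integer $h(t)$
how small $f$ is on the interval $[t,l]$. We then regard $h(t)$ as
a new position and repeat. The result is a non-increasing sequence
of integers, which we call the orbit of $l$. Two facts about
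orbits yield the distortion. First, any two functionals have
almost the same orbits at most of the coordinates where they act
on a given vector. Second, in every block subspace there are
vectors on which the last non-trivial term of the orbit lies in a
prescribed interval.

This argument needs a lower estimate for disjoint vectors and a
condition on the dual ball, which we call the interval property.
Both are automatic under the assumptions of Theorem B. For Theorem
A we deduce them from bounded distortion. The main point is the
lower estimate, since an asymptotic $\ell_p$ basis gives
information only on successive vectors. We pass to disjoint
vectors by transfinite induction on the complexity with which
their supports interlace. Each step loses a constant, and bounded
distortion allows us to recover the loss.

\section{Bounded distortion and the interval property}

In this section we fix the notation, state the known results that
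we use, and introduce the two conditions under which the
distorting norms will be defined.

\begin{ntt}
Scalars are real, subspaces are closed and infinite dimensional,
and bases are normalized. Let $\{e_i\}_i$ be a basis of $X$. For
$x=\sum_ix(i)e_i$ and $E\subset\N$ we write $Ex=\sum_{i\in
E}x(i)e_i$ and $|x|=\sum_i|x(i)|e_i$. The smallest interval
containing $\supp x$ is denoted by $\ran x$. For $f\in X^*$ we set
$(Ef)(x)=f(Ex)$. A block subspace is the closed span of an
infinite block sequence. Vectors in spaces with a basis are taken
to be finitely supported.
\end{ntt}

\subsection*{Spaces of bounded distortion}
A space $X$ has $D$-bounded distortion if for every subspace $Y$
and every equivalent norm $\tn{\cdot}$ on $Y$ there is a subspace
$Z$ of $Y$ with $d(Z,\tn{\cdot})\leqslant D$. It has bounded
distortion if this holds for some $D$.

A basis is asymptotic $\ell_p$, $1\leqslant p\leqslant\infty$, if
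there is a constant $C$ with the following property. For every $n$
there is $N$ such that every normalized block sequence
$x_1<\cdots<x_n$ supported after $N$ is $C$-equivalent to the unit
vector basis of $\ell_p^n$. For $p=\infty$ we say asymptotic
$c_0$.

\begin{thm}\label{known}
Let $X$ be a Banach space of bounded distortion.
\begin{enumerate}
\item[(i)] (\cite{MT}) $X$ contains an asymptotic $\ell_p$ basic
sequence, for some $1\leqslant p\leqslant\infty$.
\item[(ii)] (\cite{TJ}, see also \cite{G}) $X$ contains an
unconditional basic sequence.
\end{enumerate}
\end{thm}

We use these results in the following standard form.

\begin{cor}\label{reduction}
A Banach space with no arbitrarily distortable subspace has a
subspace which, in an equivalent norm, has a 1-unconditional
asymptotic $\ell_p$ basis for some $1\leqslant p\leqslant\infty$
and satisfies the following for some $D\geqslant1$.
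\begin{enumerate}
\item[(BD)] For every equivalent norm $\tn{\cdot}$, every block
subspace has a further block subspace $Z$ with
$d(Z,\tn{\cdot})\leqslant D$.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose that no subspace has bounded distortion. Then there are
subspaces $Y_1\supset Y_2\supset\cdots$ such that $Y_n$ is
$n$-distortable. Let $Y$ be the closed span of linearly
independent vectors $y_n\in Y_n$. For each $n$, the space $Y$ lies
in a finite dimensional extension of $Y_n$, and so it is
$n$-distortable. This contradicts the assumption.

Hence some subspace has bounded distortion. By Theorem
\ref{known} and a perturbation argument, it contains a basic
sequence which is both unconditional and asymptotic $\ell_p$.
Renorm its span so that the basis is 1-unconditional. An
equivalent renorming turns $D$-bounded distortion into
$D^2$-bounded distortion. Another perturbation argument gives
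(BD), with a larger constant.
\end{proof}

\subsection*{The Schreier families}
These families were introduced in \cite{AA}. The family $\cS_0$
consists of the singletons and the empty set. A non-empty set $F$
is in $\cS_{\ga+1}$ if it is the union of at most $\min F$
successive members of $\cS_\ga$. For a countable limit ordinal
$\ga$ one fixes ordinals $\ga_k\uparrow\ga$, and a non-empty set
$F$ is in $\cS_\ga$ if $F\in\cS_{\ga_k}$ for some $k\leqslant\min
F$. The empty set belongs to all the families.

We need the following well known facts (see \cite{AA},
\cite{OTW}). Each $\cS_\ga$ contains the singletons and is
hereditary, spreading and compact in $\{0,1\}^\N$. Ordered by end
extension, it is a well founded tree of rank at least
$\omega^\ga$. If $\be<\ga$, then every member of $\cS_\be$ with
sufficiently large minimum is in $\cS_\ga$.

Let $\cS_\ga^m$ be the family of unions of $m$ members of
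$\cS_\ga$, which need not be successive. It is also hereditary,
spreading and compact. The facts above yield the following.

\begin{rmk}\label{schreier}
For $0<\ga<\omega_1$ and $t\in\N$ there are $\be<\ga$ and $m\in\N$
such that every $F\in\cS_\ga$ with $\min F\leqslant t$ belongs to
$\cS_\be^m$.
\end{rmk}

\subsection*{The two conditions}
Let $X$ have a 1-unconditional basis.

\begin{dfn}
Let $1\leqslant q<\infty$. The basis satisfies a lower
$q$-estimate if there is $C$ such that
$(\sum_r\|u_r\|^q)^{1/q}\leqslant C\|\sum_ru_r\|$ for all finite
families of disjointly supported vectors $u_r$.
\end{dfn}

\begin{dfn}\label{defip}
The basis has the interval property if for every $\e>0$ there is
$K(\e)\geqslant1$ such that the following holds. If $f\in B_{X^*}$
and $I_1<\cdots<I_s$ are finite intervals with
$\|I_if\|\geqslant\e$ for all $i$, then
\[
\sum_{i=1}^s\|I_ix\|\leqslant K(\e)\|x\|\qquad\text{for all }x\in X.
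\]
\end{dfn}

\begin{rmk}\label{renorm}
If the basis satisfies a lower $q$-estimate, then
$x\mapsto\sup(\sum_r\|E_rx\|^q)^{1/q}$, with the supremum taken
over the finite partitions of $\N$, is an equivalent
1-unconditional norm. In this norm the basis is still normalized
and the lower $q$-estimate holds with $C=1$. Such a renorming
affects neither the interval property nor arbitrary
distortability.
\end{rmk}

\section{The orbits of a functional}\label{secorbits}

In this section we define the orbits and show that they are
essentially determined by the vector on which the functional acts.
Here and in the next section, $X$ has a 1-unconditional basis with
the interval property, and for some $1\leqslant q<\infty$
\begin{equation}\label{lower}
\|x+y\|^q\geqslant\|x\|^q+\|y\|^q\qquad\text{whenever }\supp x\cap\supp y=\varnothing.
\end{equation}

\begin{ntt}
Let $W$ be the set of finitely supported $f\in B_{X^*}$ with
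$f(e_i)\geqslant0$ for all $i$. For $f\in W$ and a vector $x$,
define a measure on $\N$ by
\[
\mu_{f,x}(E)=\sum_{l\in E}f(e_l)|x(l)|.
\]
Note that $\mu_{f,x}(E)\leqslant\|Ef\|\,\|Ex\|$. We say that $f\in
W$ norms a unit vector $x$ if $f(|x|)=1$ and $\supp f\subset\supp
x$. Every unit vector is normed by some $f\in W$.
\end{ntt}

Pointwise products of vectors with their norming functionals are
also the basic objects in \cite{OS} and \cite{M}.

\begin{lem}\label{control}
If $f$ norms the unit vector $x$, then for all $g\in W$ and
$E\subset\N$
\[
\mu_{g,x}(E)\leqslant\big(q\,\mu_{f,x}(E)\big)^{1/q}.
\]
\end{lem}

\begin{proof}
We have $\|x-Ex\|\geqslant1-\mu_{f,x}(E)$. By \eqref{lower},
\[
\mu_{g,x}(E)^q\leqslant\|Ex\|^q\leqslant1-(1-\mu_{f,x}(E))^q\leqslant q\,\mu_{f,x}(E).\qedhere
\]
\end{proof}

\subsection*{Orbits and their index}
Fix $0<\rho<1$. Set $\e_0=\rho$ and choose positive numbers $\e_j$
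such that
\begin{equation}\label{eps}
\e_{j+1}\leqslant\frac{\e_j}{2}\quad\text{and}\quad
2\e_{j+1}\big(K(\e_j)+1\big)\leqslant\frac{\rho}{2^{j+1}}\qquad\text{for }j\geqslant0.
\end{equation}
For $l\in\N$ and $t\in\{0,1,2,\ldots,\infty\}$ set
\[
\langle t,l\rangle=\{i\in\N:\ \min\{t,l\}\leqslant i\leqslant l\}.
\]
Thus $\langle t,l\rangle=\{l\}$ when $t\geqslant l$. We agree that
$\infty+1=\infty$.

\begin{dfn}
Let $f\in W$ and $l\in\supp f$. For $t\in\{0,1,\ldots,\infty\}$
set
\[
h_{f,l}(t)=\min\{j\geqslant0:\ \|\langle t,l\rangle f\|\geqslant\e_j\}.
\]
The $f$-orbit of $l$ is the sequence defined by
\[
t_0(f,l)=\infty,\qquad t_{r+1}(f,l)=h_{f,l}\big(t_r(f,l)\big).
\]
The index $\ind(f,l)$ is the smallest term of the orbit which is
at least 2. It may be equal to $\infty$.
\end{dfn}

The function $h_{f,l}$ is finite valued and non-decreasing. Hence
the orbit is non-increasing, and it is eventually equal to a fixed
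point of $h_{f,l}$.

\begin{rmk}
The number $h_{f,l}(t)$ plays the role of the weight or the size
of a functional in \cite{AM}. Suppose that it falls in a gap of
$\supp f$ which ends before $t$. Then the part of $f$ on $\langle
t,l\rangle$ is very small in terms of the support preceding the
gap, as in a very fast growing sequence. The next term of the
orbit measures $f$ from that gap up to $l$.
\end{rmk}

\subsection*{The basic evaluation}
For $f,g\in W$ and $j\geqslant0$, let $B_j(f,g)$ be the set of all
$l\in\N$ for which there is $t\in\{0,1,\ldots,\infty\}$ with
\begin{equation}\label{bad}
\|\langle t,l\rangle f\|\geqslant\e_j\quad\text{and}\quad
\|\langle t+1,l\rangle g\|<\e_{j+1}.
\end{equation}

\begin{lem}\label{basic}
For every unit vector $x$ we have
$\mu_{g,x}(B_j(f,g))\leqslant\rho2^{-j-1}$.
\end{lem}

\begin{proof}
Set $c_0=0$ and, for as long as possible, let $c_i$ be the least
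integer greater than $c_{i-1}$ with
$\|(c_{i-1},c_i]f\|\geqslant\e_j$. This gives $c_1<\cdots<c_s$.
Set $I_i=(c_{i-1},c_i]$ for $i\leqslant s$ and
$I_{s+1}=(c_s,\infty)$. By the interval property,
\[
\sum_{i=1}^{s+1}\|I_ix\|\leqslant K(\e_j)+1.
\]
By the choice of the $c_i$, every interval $I$ with
$\|If\|\geqslant\e_j$ contains one of $c_1,\ldots,c_s$.

Set $B=B_j(f,g)\cap\supp x$. Let $l\in B\cap I_i$ and let $t$ be
as in \eqref{bad}. If $l=c_i$, then $g(e_l)<\e_{j+1}$. Otherwise
$\langle t,l\rangle$ contains one of $c_1,\ldots,c_{i-1}$. Then
$t\leqslant c_{i-1}$, and so $\|(c_{i-1},l]g\|<\e_{j+1}$. Applying
this to the largest $l$ of the second kind, we get $\|(B\cap
I_i)g\|\leqslant2\e_{j+1}$. Therefore
\[
\mu_{g,x}(B)\leqslant2\e_{j+1}\sum_{i=1}^{s+1}\|I_ix\|,
\]
and the result follows from \eqref{eps}.
\end{proof}

The shift from $t$ to $t+1$ in \eqref{bad} prevents errors from
accumulating along an orbit, as the next proof shows. Set
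$\psi(s)=s+(qs)^{1/q}$ for $s>0$.

\begin{prp}\label{compare}
Let $f$ norm the unit vector $x$, let $g\in W$ and let
$c\geqslant0$ be an integer. Then there is $E\subset\N$ with
$\mu_{g,x}(E)\leqslant\psi(\rho2^{-c})$ such that every $l\in\supp
g\setminus E$ is in $\supp f$ and satisfies, for all $r\geqslant0$,
\begin{align*}
t_r(g,l)&\leqslant\max\{t_r(f,l),c\}+1,\\
t_r(f,l)&\leqslant\max\{t_r(g,l),c\}+1.
\end{align*}
\end{prp}

\begin{proof}
Set $E=E'\cup E''$, where
\[
E'=\bigcup_{j\geqslant c}B_j(f,g),\qquad
E''=(\N\setminus\supp f)\cup\bigcup_{j\geqslant c}B_j(g,f).
\]
Lemma \ref{basic} gives $\mu_{g,x}(E')\leqslant\rho2^{-c}$ and
$\mu_{f,x}(E'')\leqslant\rho2^{-c}$. The bound for $\mu_{g,x}(E)$
follows from Lemma \ref{control}.

Let $l\in\supp g\setminus E$. Given $t$, set
$j=\max\{h_{f,l}(t),c\}$. Then $\|\langle t,l\rangle
f\|\geqslant\e_j$ and $l\notin B_j(f,g)$, so
\begin{equation}\label{step}
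h_{g,l}(t+1)\leqslant\max\{h_{f,l}(t),c\}+1.
\end{equation}
We prove the first inequality by induction. It is trivial for
$r=0$. Assume it for $r$. If $t_r(f,l)\geqslant c$, then by
\eqref{step}
\[
t_{r+1}(g,l)\leqslant h_{g,l}\big(t_r(f,l)+1\big)\leqslant\max\{t_{r+1}(f,l),c\}+1.
\]
If $t_r(f,l)<c$, then $t_{r+1}(g,l)\leqslant t_r(g,l)\leqslant
c+1$. The second inequality is proved by exchanging $f$ and $g$.
\end{proof}

\section{Vectors with prescribed index}\label{secvectors}

We keep the assumptions of the previous section and assume in
addition that $X$ does not contain $\ell_1$. We construct, in
every block subspace, vectors on which all functionals have their
index in a prescribed interval, apart from a set of small measure.
This shows that $X$ is arbitrarily distortable.

\subsection*{Special combinations}
The first lemma gives a substitute for the rescaled special convex
combinations which are called $(C,\theta,n)$ vectors in
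\cite{AM}. It is essential that the constant $M$ does not depend
on the block sequence.

\begin{lem}\label{special}
For $0<\e\leqslant1$ and $\eta>0$ there is $M=M(\e,\eta)$ with the
following property. Every normalized block sequence $\{x_i\}_i$
has a finite combination $v=\sum_ia_ix_i$, with $a_i\geqslant0$,
such that:
\begin{enumerate}
\item[(i)] $\|v\|=1$ and $\sum_ia_i\leqslant M$.
\item[(ii)] $\sum\{a_i:\ \|(\ran x_i)f\|\geqslant\e\}\leqslant\eta$
for every $f\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $K=K(\e)$, choose $N\in\N$ with $2KN^{-1/q}\leqslant\eta$ and
set $M=2KN$. Let $\cF$ be the family of finite sets $F$ for which
there is $f\in W$ with $\|(\ran x_i)f\|\geqslant\e$ for all $i\in
F$. It is hereditary and contains the singletons. By the interval
property,
\begin{equation}\label{ellone}
\sum_{i\in F}b_i\leqslant K\Big\|\sum_{i\in F}b_ix_i\Big\|
\qquad\text{for }F\in\cF\text{ and }b_i\geqslant0.
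\end{equation}
Since $X$ does not contain $\ell_1$, there is a finitely supported
sequence $b_i\geqslant0$ with $\sum_ib_i>2NK\|\sum_ib_ix_i\|$.

Choose pairwise disjoint subsets $F_1,F_2,\ldots$ of its support,
all in $\cF$, so that at each step $m_s=\sum_{i\in F_s}b_i$ is as
large as possible. The sequence $\{m_s\}_s$ is non-increasing, and
by \eqref{ellone}
\[
\sum_sm_s=\sum_ib_i>2Nm_1.
\]
Hence the inequality $m_{s+N}\leqslant m_s/2$ fails for some $s$.
For this $s$ set $H=F_s\cup\cdots\cup F_{s+N-1}$ and $w=\sum_{i\in
H}b_ix_i$. By \eqref{lower} and \eqref{ellone} we have
$\|w\|\geqslant N^{1/q}m_s/(2K)>0$. Also $\sum_{i\in
H}b_i\leqslant Nm_s$, and the choice of $F_s$ gives $\sum_{i\in
F\cap H}b_i\leqslant m_s$ for all $F\in\cF$. The vector
$v=w/\|w\|$ satisfies (i) and (ii).
\end{proof}

\subsection*{Gaps in the orbits}
For integers $Q\leqslant P$, we say that an orbit $\{t_r\}_r$
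jumps over $(Q,P]$ if there is $r$ with $t_r>P$ and
$t_{r+1}\leqslant Q$.

\begin{lem}\label{gap}
Let $\{x_i\}_i$ be a normalized block sequence and $\eta>0$. There
are $Q\in\N$ and an infinite set $L\subset\N$ with the following
property. For every $P\geqslant Q$, all sufficiently large $i\in
L$ satisfy
\[
\mu_{g,x_i}\{l\in\supp g:\ \text{the $g$-orbit of $l$ does not jump over }(Q,P]\}\leqslant\eta
\]
for every $g\in W$.
\end{lem}

\begin{proof}
Let $f_i$ norm $x_i$ and consider the probability measure
$\mu_i=\mu_{f_i,x_i}$. For $l\in\supp f_i$, the function
$h_{f_i,l}$ is constant on $\{0,\ldots,\min\supp x_i\}$. So the
$f_i$-orbit of $l$ takes at most two values in this set. Choose
$L$ such that
\[
\pi(t)=\lim_{i\in L}\mu_i\{l:\ t\text{ is a term of the $f_i$-orbit of }l\}
\]
exists for every integer $t\geqslant0$. Then
$\sum_t\pi(t)\leqslant2$.

Next we estimate the fixed points. If $h_{f_i,l}(t)=t\geqslant1$,
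then $\|\langle t,l\rangle f_i\|<\e_{t-1}$. For a given $t$, those
$l\geqslant t$ which satisfy this lie in one interval on which
$f_i$ has norm less than $\e_{t-1}$. Each $l<t$ which satisfies it
has $f_i(e_l)<\e_{t-1}$. Therefore
\[
\mu_i\{l:\ h_{f_i,l}(t)=t\}\leqslant t\e_{t-1}\leqslant t2^{1-t}.
\]

Choose $\tau>0$ with $(2q\tau)^{1/q}\leqslant\eta/2$, and then $c$
with
\[
\sum_{t>c}\pi(t)<\tau,\qquad\sum_{t>c}t2^{1-t}<\tau,\qquad\psi(\rho2^{-c})\leqslant\eta/2.
\]
Set $Q=c+1$ and let $P\geqslant Q$. Let $H_i$ be the set of
$l\in\supp f_i$ whose $f_i$-orbit has a term in $(c,P+1]$ or has
its eventual value greater than $c$. For all large $i\in L$ we
have $\mu_i(H_i)\leqslant2\tau$.

Fix such an $i$ and $g\in W$. Let $E$ be given by Proposition
\ref{compare} for $x_i$, $f_i$, $g$ and $c$. By Lemma
\ref{control}, $\mu_{g,x_i}(E\cup H_i)\leqslant\eta$. If
$l\in\supp g\setminus(E\cup H_i)$, there is $r$ with
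$t_r(f_i,l)>P+1$ and $t_{r+1}(f_i,l)\leqslant c$. Proposition
\ref{compare} gives $t_r(g,l)>P$ and $t_{r+1}(g,l)\leqslant Q$.
\end{proof}

The next lemma produces a vector whose orbits visit the gap just
before its support.

\begin{lem}\label{landing}
Let $Y$ be a block subspace, $R\in\N$ and $\eta>0$. There is a
unit vector $v\in Y$ with $R<\min\supp v$ and with the following
property. If $f\in W$ and $\supp f\cap(R,\max\supp v]\subset\supp
v$, then
\[
\mu_{f,v}\{l\in\supp f:\ \text{the $f$-orbit of $l$ has no term in }(R,\min\supp v]\}\leqslant2\eta.
\]
\end{lem}

\begin{proof}
Set $M=M(\e_R,\eta)$. Apply Lemma \ref{gap} to a normalized block
sequence in $Y$, with $\eta/M$ in place of $\eta$, and obtain $Q$.
Choose a subsequence $\{x_i\}_i$ such that, with
\[
P_1=\max\{Q,R\},\qquad P_i=\max\supp x_{i-1}\quad\text{for }i>1,
\]
we have $P_i<\min\supp x_i$ and $x_i$ satisfies the conclusion of
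Lemma \ref{gap} for $P=P_i$. Let $v=\sum_ia_ix_i$ be given by
Lemma \ref{special} for $\e_R$ and $\eta$.

Let $f$ be as in the statement. We have
$\mu_{f,v}=\sum_ia_i\mu_{f,x_i}$. Discard the supports of those
$x_i$ for which $\|(\ran x_i)f\|\geqslant\e_R$. Their total
measure is at most $\eta$. From every other $\supp x_i$ discard
the points whose $f$-orbit does not jump over $(Q,P_i]$. Their
total measure is at most $\sum_ia_i\eta/M\leqslant\eta$.

Let $l\in\supp f\cap\supp v$ be a remaining point, with $l\in\supp
x_i$. There is $r$ with $t_r(f,l)>P_i$ and $t_{r+1}(f,l)\leqslant
Q<\min\supp v$. By the assumption on $f$, the set $\langle
t_r(f,l),l\rangle\cap\supp f$ is contained in $\supp x_i$. Hence
$\|\langle t_r(f,l),l\rangle f\|<\e_R$, which means that
$t_{r+1}(f,l)>R$.
\end{proof}

\subsection*{The distorting norms}
We now form a special combination of a rapidly increasing sequence
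of the vectors just constructed. This is the counterpart of the
exact vectors of \cite{AM}. Set
\[
\de=\psi(\rho)+(4q\rho)^{1/q}.
\]

\begin{prp}\label{exact}
For every integer $k\geqslant2$ there is $k'>k$ such that every
block subspace contains a unit vector $x$ with
\[
\mu_{g,x}\{l\in\supp g:\ \ind(g,l)\notin[k,k'+1]\}\leqslant\de\qquad\text{for all }g\in W.
\]
\end{prp}

\begin{proof}
Set $M=M(\e_k,\rho)$ and choose $k'>k$ with
$M\e_{k'}\leqslant\rho$. In the given block subspace choose
$v_1<v_2<\cdots$, where $v_j$ is provided by Lemma \ref{landing}
for $\eta=\rho/(2M)$ and $R=R_j$, with
\[
R_1=k',\qquad R_j=\max\supp v_{j-1}\quad\text{for }j>1.
\]
Let $x=\sum_ja_jv_j$ be given by Lemma \ref{special} for $\e_k$
and $\rho$, and let $f$ norm $x$. Since $\supp f\subset\supp x$,
Lemma \ref{landing} applies to $f$ and each $v_j$.

Let $H$ be the set of $l\in\supp f$ for which at least one of the
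following holds, where $j$ is determined by $l\in\supp v_j$.
\begin{enumerate}
\item[(a)] The $f$-orbit of $l$ has no term in $(R_j,\min\supp v_j]$.
\item[(b)] $\|(\ran v_j)f\|\geqslant\e_k$.
\item[(c)] $\|[\min\supp v_j,l]f\|<\e_{k'}$.
\item[(d)] $\|[1,l]f\|<\e_0$.
\end{enumerate}
Each condition defines a set of $\mu_{f,x}$-measure at most
$\rho$. For (a) this follows from Lemma \ref{landing} and
$\sum_ja_j\leqslant M$, and for (b) from Lemma \ref{special}. The
points of $\supp v_j$ satisfying (c) lie in an interval on which
$f$ has norm less than $\e_{k'}$, so (c) contributes at most
$M\e_{k'}$. In the same way (d) contributes at most $\e_0=\rho$.
Thus $\mu_{f,x}(H)\leqslant4\rho$.

Let $l\in\supp f\setminus H$, with $l\in\supp v_j$. Since (a)
fails, there is $r$ with $R_j<t_r(f,l)\leqslant\min\supp v_j$.
Then $\langle t_r(f,l),l\rangle f=[\min\supp v_j,l]f$. Since (b)
and (c) fail, the norm of this functional lies in
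$[\e_{k'},\e_k)$. Using also that $k'<\min\supp f$ and that (d)
fails, we obtain
\[
k<t_{r+1}(f,l)\leqslant k'\qquad\text{and}\qquad t_{r+2}(f,l)=0.
\]

Finally let $g\in W$, and let $E$ be given by Proposition
\ref{compare} with $c=0$. By Lemma \ref{control},
$\mu_{g,x}(E\cup H)\leqslant\de$. For $l\in\supp g\setminus(E\cup
H)$ and $r$ as above,
\[
k\leqslant t_{r+1}(g,l)\leqslant k'+1\qquad\text{and}\qquad t_{r+2}(g,l)\leqslant1.
\]
Hence $\ind(g,l)=t_{r+1}(g,l)\in[k,k'+1]$.
\end{proof}

\begin{thm}\label{criterion}
Let $X$ have a 1-unconditional basis which has the interval
property and satisfies a lower $q$-estimate for some $q<\infty$.
If $X$ does not contain $\ell_1$, then $X$ is arbitrarily
distortable.
\end{thm}

\begin{proof}
By Remark \ref{renorm} we may assume \eqref{lower}. Fix $\rho$.
For $J\subset\N$ set
\[
\|x\|_J=\sup_{g\in W}\mu_{g,x}\{l\in\supp g:\ \ind(g,l)\in J\}.
\]
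The index does not depend on $x$, so this is a seminorm, and
$\|x\|_J\leqslant\|x\|$. Proposition \ref{exact} gives intervals
$J_1<J_2<\cdots$ such that, for each $n$, every block subspace
contains a unit vector $x$ with
\begin{equation}\label{biorth}
\|x\|_{J_n}\geqslant1-\de\qquad\text{and}\qquad\|x\|_{J_m}\leqslant\de\quad\text{for all }m\neq n.
\end{equation}
Set $\tn{x}=\de\|x\|+\|x\|_{J_1}$. By \eqref{biorth} for $n=1,2$,
we have $d(Y,\tn{\cdot})\geqslant1/(2\de)$ for every block
subspace $Y$. By perturbation the same holds for every subspace.
Since $\de\to0$ as $\rho\to0$, the proof is complete.
\end{proof}

\section{Block sequences in spaces of bounded distortion}

In this section we show that bounded distortion yields both
conditions of Theorem \ref{criterion} on a block subspace.
Throughout, $X$ has a 1-unconditional basis and satisfies (BD)
with constant $D$. The assumptions of Sections \ref{secorbits} and
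\ref{secvectors} are no longer in force.

\subsection*{Lower estimates for disjoint vectors}
In this subsection the basis is asymptotic $\ell_p$, with
$1\leqslant p<\infty$. In particular $X$ does not contain $c_0$.
After passing to a subsequence of the basis, there is
$A\geqslant1$ such that
\begin{equation}\label{asymp}
\frac1A\sum_{i=1}^n\|x_i\|^p\leqslant\Big\|\sum_{i=1}^nx_i\Big\|^p\leqslant A\sum_{i=1}^n\|x_i\|^p
\end{equation}
for all successive vectors $x_1,\ldots,x_n$ supported in
$[n,\infty)$.

\begin{lem}\label{deep}
Let $\{z_k\}_k$ be a normalized block sequence, $\cG$ a compact
hereditary family of finite subsets of $\N$, and $\eta>0$. There
is a unit vector $x=\sum_ka_kz_k$ with $\|\sum_{k\in
G}a_kz_k\|\leqslant\eta$ for all $G\in\cG$.
\end{lem}

\begin{proof}
Let $Z$ be the closed span of $\{z_k\}_k$. Let $\Omega$ be the set
of all $\phi\in B_{Z^*}$ such that
$\phi(z_k)\in\eta2^{-k-1}\mathbb{Z}$ for all $k$ and
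$\{k:\phi(z_k)\neq0\}\in\cG$. This set is countable and
$w^*$-compact. Suppose that the lemma fails. Then every unit
vector is given a value greater than $\eta$ by a functional in
$B_{Z^*}$ supported on a member of $\cG$. Rounding its coordinates
towards zero, we get
$\sup_{\phi\in\Omega}\phi(x)\geqslant\eta\|x\|/2$ on $Z$. Thus $Z$
embeds into $C(\Omega)$. By \cite{PS}, every subspace of
$C(\Omega)$, for $\Omega$ countable and compact, contains $c_0$.
This is a contradiction.
\end{proof}

\begin{dfn}
A partition $E_1,\ldots,E_n$ of $\N$, in which empty sets are
allowed, is carried by a finite set $F$ if $i$ and $i+1$ lie in
the same $E_r$ whenever $i\notin F$. For $\ga<\omega_1$ and
$m,n\in\N$ set
\[
\nu_{\ga,m,n}(x)=\sup\Big(\sum_{r=1}^n\|E_rx\|^p\Big)^{1/p},
\]
where the supremum is over the partitions into $n$ sets which are
carried by a member of $\cS_\ga^m$.
\end{dfn}

This is a norm, and $\|x\|\leqslant\nu_{\ga,m,n}(x)\leqslant
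n\|x\|$. The next proof rests on the following observation.
Repeated partitioning increases $m$ and $n$ but leaves $\ga$
unchanged, while the bound inherited from smaller ordinals depends
on neither $m$ nor $n$.

\begin{prp}\label{ordinal}
For all $\ga<\omega_1$ and $m,n\in\N$, every block subspace has a
further block subspace on which
$\nu_{\ga,m,n}(x)\leqslant2D\|x\|$.
\end{prp}

\begin{proof}
Assume that the statement holds for all ordinals less than $\ga$,
and that it fails for $\ga$, $m$, $n$ and a block subspace $Y$. By
(BD) we may pass to a block subspace, again denoted by $Y$, such
that
\begin{equation}\label{gain}
\nu_{\ga,m,n}(u)\geqslant2\|u\|\qquad\text{for all }u\in Y.
\end{equation}
For $i\in\N$ set $M_i=m(1+n+\cdots+n^{i-1})$ and
$\nu_i=\nu_{\ga,M_i,n^i}$. Fix $j$ with
\begin{equation}\label{choicej}
2^{jp}>A^2(2D)^p,
\end{equation}
and set $M=M_j$ and $N=n^j$.

Choose a normalized block sequence $\{z_k\}_k$ in $Y$, supported
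after $2M+1$, such that the following holds for every $k$.
\begin{enumerate}
\item[($*$)] Let $E_1,\ldots,E_N$ be a partition carried by the
union of at most $M$ sets $F\in\cS_\ga$, each with $\min
F\leqslant\max\supp z_k$. Then
$\sum_r\|E_ru\|^p\leqslant(2D)^p\|u\|^p$ for all
$u\in\spn\{z_i:i>k\}$.
\end{enumerate}
For $\ga=0$ this is automatic, as $\supp u$ lies in a single
$E_r$. Let $\ga>0$. Once $z_k$ is chosen, Remark \ref{schreier}
gives $\be<\ga$ and $m'$ such that all the unions in ($*$) are in
$\cS_\be^{m'}$. By the inductive assumption we pass to a further
block subspace on which $\nu_{\be,m',N}\leqslant2D\|\cdot\|$, and
we choose all the later vectors there.

Let $\cG$ be the family of finite sets $G$ with $\{\max\supp
z_k:k\in G\}\in\cS_\ga^m$. Fix $\eta>0$ and let $x=\sum_ka_kz_k$
be given by Lemma \ref{deep}. In particular $|a_k|\leqslant\eta$
for all $k$. We estimate $\nu_j(x)$ from both sides.\vskip3pt

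\noindent{\em Upper estimate.} Let $E_1,\ldots,E_N$ be carried by
$F_1\cup\cdots\cup F_M$, where the sets $F_s\in\cS_\ga$ may be
assumed non-empty. Let $k_s$ be the least $k$ with $\min
F_s\leqslant\max\supp z_k$. Split $x$ into at most $2M+1$
successive vectors $u$, namely the single terms $a_kz_k$ with
$k\in\{k_1,\ldots,k_M\}$, and the sums over the maximal intervals
of the remaining indices.

For a single term, $\sum_r\|E_ru\|^p\leqslant N\eta^p$. Let $u$ be
one of the other vectors, and let its interval of indices begin at
$k+1$. If $k_s>k$, then $F_s$ lies after $\supp u$. So, up to
$\max\supp u$, the partition agrees with one carried by the union
of the $F_s$ with $k_s\leqslant k$. Hence
$\sum_r\|E_ru\|^p\leqslant(2D)^p\|u\|^p$, by ($*$) if $k\geqslant1$
and trivially if $k=0$. Using \eqref{asymp} twice, we get
\[
\sum_{r=1}^N\|E_rx\|^p\leqslant A\sum_u\sum_{r=1}^N\|E_ru\|^p
\leqslant A^2(2D)^p+AMN\eta^p.
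\]
Therefore
\begin{equation}\label{upperj}
\nu_j(x)^p\leqslant A^2(2D)^p+AMN\eta^p.
\end{equation}

\noindent{\em Lower estimate.} Call a vector of the form
$\sum_{k\in H}a_kz_k$ a subsum of $x$. We show that there are
constants $C_i$, depending only on $i$ and $n$, such that
\begin{equation}\label{lowerj}
\nu_i(u)\geqslant2^i\|u\|-C_i\eta\qquad\text{for every subsum }u.
\end{equation}
For $i=1$ this is \eqref{gain}, with $C_1=0$. Assume it for $i$
and let $u$ be a subsum. Choose a partition $E_1,\ldots,E_n$,
carried by some $F\in\cS_\ga^m$, at which $\nu_{\ga,m,n}(u)$ is
attained. Since $\cS_\ga^m$ is hereditary and spreading, the set
$G=\{k:F\cap\ran z_k\neq\varnothing\}$ is in $\cG$. Let $u'$ be
obtained from $u$ by deleting the terms with index in $G$. Then
$\|u-u'\|\leqslant\eta$, and each $u_r=E_ru'$ is again a subsum.
By \eqref{gain},
\[
\Big(\sum_{r=1}^n\|u_r\|^p\Big)^{1/p}\geqslant2\|u\|-n\eta.
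\]
Intersect each $E_r$ with the sets of a partition at which
$\nu_i(u_r)$ is attained. This gives a partition of $\N$ into
$n^{i+1}$ sets, carried by a union of $m+nM_i=M_{i+1}$ members of
$\cS_\ga$. By unconditionality and the inductive assumption,
\[
\nu_{i+1}(u)\geqslant\Big(\sum_{r=1}^n\nu_i(u_r)^p\Big)^{1/p}
\geqslant2^{i+1}\|u\|-n(2^i+C_i)\eta.
\]
This proves \eqref{lowerj}.\vskip3pt

Combining \eqref{upperj} with \eqref{lowerj} for $u=x$ and $i=j$,
and letting $\eta\to0$, we get $2^{jp}\leqslant A^2(2D)^p$. This
contradicts \eqref{choicej}.
\end{proof}

We pass from all countable ordinals to a single sequence by a
boundedness argument, of the kind introduced in Banach space
theory by J. Bourgain \cite{B}.

\begin{prp}\label{cotype}
There is a normalized block sequence in $X$ which satisfies a
lower $q$-estimate for some $q<\infty$.
\end{prp}

\begin{proof}
Fix an integer $n\geqslant(6D)^p$. Let $\mathcal{T}$ be the tree
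of all finite block sequences $(y_1,\ldots,y_s)$, with rational
coordinates, such that
\begin{equation}\label{ndisjoint}
\Big(\sum_{r=1}^n\|u_r\|^p\Big)^{1/p}\leqslant3D\Big\|\sum_{r=1}^nu_r\Big\|
\end{equation}
whenever $u_1,\ldots,u_n$ are linear combinations of pairwise
disjoint subsets of $\{y_1,\ldots,y_s\}$. This tree is countable.

Let $\ga<\omega_1$. By Proposition \ref{ordinal} and a small
perturbation, there is a block sequence $\{y_k\}_k$ with rational
coordinates on whose span $\nu_{\ga,1,n}\leqslant3D\|\cdot\|$. If
$G\in\cS_\ga$, then $F=\{\max\supp y_k:k\in G\}\in\cS_\ga$. Any
$n$ combinations of disjoint subsets of $\{y_k\}_{k\in G}$ are
separated by a partition carried by $F$. Hence $(y_k)_{k\in
G}\in\mathcal{T}$, and the tree $\cS_\ga$ embeds into
$\mathcal{T}$.

A countable well founded tree has countable rank. So $\mathcal{T}$
has an infinite branch, and we let $\{y_k\}_k$ be its
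normalization. By \eqref{ndisjoint}, the sum of $n$ disjoint
combinations of $\{y_k\}_k$, each of norm at least $a$, has norm
at least $2a$. By iteration, the sum of $n^i$ of them has norm at
least $2^ia$. Now let $u_1,u_2,\ldots$ be finitely many disjoint
combinations with non-increasing norms and $\|\sum_ru_r\|=1$. Then
$\|u_r\|\leqslant2^{-i}$ for $r\geqslant n^i$. If $2^q>n$, it
follows that
\[
\sum_r\|u_r\|^q\leqslant\sum_{i=0}^\infty n^{i+1}2^{-iq}<\infty.\qedhere
\]
\end{proof}

\subsection*{The interval property}
Here the basis need not be asymptotic $\ell_p$. The proof uses a
derivation of Szlenk type. Applying bounded distortion along a
well founded tree is an idea from \cite{TJ}. The proposition is
close to the result of \cite{P}, where a hereditarily large
$\ell_1$-index is shown to give either an arbitrarily distortable
subspace or higher order asymptotic $\ell_1$ estimates.

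\begin{prp}\label{interval}
If $X$ does not contain $\ell_1$, then every block subspace of $X$
contains a normalized block sequence with the interval property.
\end{prp}

\begin{proof}
For a fixed $\e$, the condition of Definition \ref{defip} passes
to normalized block sequences, by the Hahn-Banach theorem. It is
also preserved, with a larger constant, when finitely many vectors
are placed in front of a block sequence. By diagonalization it is
therefore enough to treat one $\e>0$.\vskip3pt

\noindent{\em Step 1: A rank.} Let $\cD$ be the set of finite
sequences $s=(s(1),\ldots,s(n))$ such that $s(i)$ is a
non-negative integer multiple of $\e2^{-i-1}$ and
$\|\sum_is(i)e_i^*\|\leqslant1$. We identify $s$ with this
functional. There are finitely many members of $\cD$ of each
length. We write $s\preceq s'$ if $s$ is an initial segment of
$s'$.

For a block subspace $Y$ define $\cD^0(Y)=\cD$, and take
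intersections at limit ordinals. Let $s\in\cD^{\al+1}(Y)$ if for
every $N$ there are $s'\in\cD^\al(Y)$ with $s\preceq s'$ and a
unit vector $y\in Y$, supported after $N$, with
$s'(|y|)\geqslant\e/2$. These sets decrease with $\al$ and are
closed under taking initial segments.

Suppose that $\cD^\al(Y)=\cD^{\al+1}(Y)\neq\varnothing$. Then
there are $s_1\preceq s_2\preceq\cdots$ and a normalized block
sequence $\{y_k\}_k$ with $s_k(|y_k|)\geqslant\e/2$. Such a block
sequence is equivalent to the basis of $\ell_1$, which is
excluded. Since $\cD$ is countable, each $s\in\cD$ therefore has a
countable rank
\[
o_Y(s)=\max\{\al:\ s\in\cD^\al(Y)\}.
\]
If all but finitely many basis vectors of $Z$ lie in $Y$, then
$o_Z\leqslant o_Y$. Enumerate $\cD$, minimize the ranks one after
the other along a decreasing sequence of block subspaces, and
diagonalize. We obtain, inside the given block subspace, a block
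subspace $Y$ with $o_Z=o_Y$ for all block subspaces $Z$ of $Y$.
Write $o=o_Y$. This rank has two properties.
\begin{enumerate}
\item[(a)] For each $s\in\cD$ there is $N(s)$ such that
$o(s')<o(s)$ whenever $s\preceq s'$ and $s'(|y|)\geqslant\e/2$ for
some unit vector $y\in Y$ supported after $N(s)$.
\item[(b)] If $\al<o(s)$, then every block subspace of $Y$ has a
further block subspace $Z$ such that, for each $z\in Z$, there is
$s'\succeq s$ with $o(s')\geqslant\al$ and
$s'(|z|)\geqslant\frac{\e}{4D}\|z\|$.
\end{enumerate}
Property (a) says that $s\notin\cD^{o(s)+1}(Y)$. For (b) consider
the seminorm
\[
\sigma(x)=\sup\{s'(|x|):\ s\preceq s',\ o(s')\geqslant\al\}\leqslant\|x\|.
\]
Since the rank is the same in all block subspaces of $Y$, each of
them contains a unit vector with $\sigma\geqslant\e/2$. Apply (BD)
to the norm $\sigma+\frac{\e}{4D}\|\cdot\|$. On the unit sphere of
the resulting block subspace this norm is greater than
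$\frac{\e}{2D}$. Hence $\sigma>\frac{\e}{4D}$ there, and (b)
follows.\vskip3pt

\noindent{\em Step 2: The block sequence.} Choose block subspaces
$Y=Y_1\supset Y_2\supset\cdots$ and unit vectors $y_k\in Y_k$ as
follows. Given $y_k$, set $n_k=\max\supp y_k$. Choose $Y_{k+1}$
supported after $n_k$ and after $N(s)$ for all $s$ of length at
most $n_k$. Require also that $Y_{k+1}$ satisfies the conclusion
of (b) for $s$ and $\al=o(s'')$, whenever $s$ and $s''$ have
length at most $n_k$ and $o(s'')<o(s)$. These are finitely many
requirements.\vskip3pt

\noindent{\em Step 3: The estimate.} Let $V$ be the closed span of
$\{y_k\}_k$. In this step intervals refer to this basis, while
absolute values still refer to $\{e_i\}_i$. Let $f\in B_{V^*}$ and
$I_1<\cdots<I_r$ satisfy $\|I_jf\|\geqslant\e$, and set $k_j=\max
I_j$. We may assume that $r\geqslant3$.

Extend $f$ to a functional in $B_{X^*}$. Let $\phi(i)$ be the
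largest integer multiple of $\e2^{-i-1}$ not exceeding $|f(e_i)|$,
and set $s_j=(\phi(i))_{i\leqslant n_{k_j}}\in\cD$. For each $j$
there is a unit vector $y\in\spn\{y_k:k\in I_j\}$ with
$f(y)\geqslant\e$, and then $s_j(|y|)\geqslant\e/2$. By (a),
\[
o(s_1)>o(s_2)>\cdots>o(s_r).
\]

Let $x\in V$. We choose $g_1\preceq\cdots\preceq g_{r-1}$ in $\cD$
such that $g_j$ has length at most $n_{k_{j+1}}$, $o(g_j)\geqslant
o(s_j)$ and, for $j\geqslant2$,
\begin{equation}\label{norming}
g_j(|I_{j+1}x|)\geqslant\frac{\e}{4D}\|I_{j+1}x\|.
\end{equation}
Set $g_1=s_1$ and suppose that $g_{j-1}$ has been chosen. Both
$g_{j-1}$ and $s_j$ have length at most $n_{k_j}$, and
$o(s_j)<o(g_{j-1})$. Since $I_{j+1}x\in Y_{k_j+1}$, Step 2 gives
$g_j\succeq g_{j-1}$ which satisfies $o(g_j)\geqslant o(s_j)$ and
\eqref{norming}. If its length exceeds $n_{k_{j+1}}$, we truncate
it there. This preserves \eqref{norming} and does not decrease the
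rank.

Applying $g_{r-1}$ to $|x|$, we get
$\sum_{j\geqslant3}\|I_jx\|\leqslant\frac{4D}{\e}\|x\|$. So the
condition of Definition \ref{defip} holds with constant $2+4D/\e$.
\end{proof}

\section{Arbitrarily distortable spaces and subspaces}

In this last section we prove the two theorems of the introduction
and derive some consequences.

\subsection*{The trichotomy}

\begin{proof}[Proof of Theorem A]
Assume that the space has no subspace satisfying (i) or (iii). Let
$X$ be the renormed subspace given by Corollary \ref{reduction}.
Its basis is 1-unconditional and asymptotic $\ell_p$. We show that
$p=\infty$, so that (ii) holds.

Suppose that $p<\infty$. By Proposition \ref{cotype}, some
normalized block sequence satisfies a lower $q$-estimate with
$q<\infty$. By Proposition \ref{interval} it has a normalized
block sequence with the interval property, and this one inherits
the lower $q$-estimate. By Theorem \ref{criterion}, its closed
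span is arbitrarily distortable. This is a contradiction.
\end{proof}

\begin{cor}
Let $X$ have an asymptotic $\ell_p$ basis. If $1<p<\infty$, or if
$p=1$ and $X$ does not contain $\ell_1$, then every subspace of
$X$ has an arbitrarily distortable subspace.
\end{cor}

\begin{proof}
Every basic sequence in $X$ has a block sequence which is
equivalent to a block sequence of the basis. So $X$ has no
asymptotic $c_0$ subspace, and for $p>1$ it does not contain
$\ell_1$. Apply Theorem A.
\end{proof}

\begin{cor}
For an infinite dimensional Banach space $X$ of finite cotype, the
following assertions are equivalent.
\begin{enumerate}
\item[(i)] $X$ has no arbitrarily distortable subspace.
\item[(ii)] Every subspace of $X$ contains $\ell_1$.
\item[(iii)] $X$ has no distortable subspace.
\end{enumerate}
\end{cor}

\begin{proof}
An asymptotic $c_0$ space contains $\ell_\infty^n$ uniformly, so
it does not embed into $X$. Hence (i) implies (ii), by Theorem A.
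By James's theorem \cite{J}, a space containing $\ell_1$ is not
distortable, so (ii) implies (iii). Clearly (iii) implies (i).
\end{proof}

\subsection*{Distortion of the whole space}

\begin{proof}[Proof of Theorem B]
We may assume that the basis is 1-unconditional. Since $X$ does
not contain $\ell_1^n$ uniformly, both $X$ and $X^*$ have finite
cotype \cite{MP}. So the basis and its biorthogonal functionals
satisfy a lower $q$-estimate, for some $q<\infty$ and some
constant $C$. If $f\in B_{X^*}$, there are at most $(C/\e)^q$
disjoint intervals $I$ with $\|If\|\geqslant\e$. The interval
property follows, and Theorem \ref{criterion} applies.
\end{proof}

\begin{cor}
The space $L_p[0,1]$, $1<p<\infty$, is arbitrarily distortable. A
subspace of $L_1[0,1]$ is arbitrarily distortable if it is
reflexive, and otherwise it is not distortable.
\end{cor}

\begin{proof}
The Haar system is an unconditional basis of $L_p[0,1]$, so the
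first assertion follows from Theorem B. A reflexive subspace of
$L_1[0,1]$ embeds into $L_p[0,1]$ for some $p>1$ \cite{R}, and
arbitrary distortability passes to subspaces. A non-reflexive
subspace of $L_1[0,1]$ contains $\ell_1$ \cite{KP}, and so it is
not distortable.
\end{proof}

\subsection*{Some final remarks}
The estimates \eqref{biorth} give more than distortion. For a norm
satisfying \eqref{lower}, they provide an asymptotic biorthogonal
system in the sense of \cite{GM}, with arbitrarily small constant.
When $X=\ell_2$, Sections \ref{secorbits} and \ref{secvectors}
give a proof of the theorem of Odell and Schlumprecht which uses
no auxiliary space.

Theorem A does not decide which asymptotic $c_0$ spaces have
bounded distortion. Our construction does not apply to them, since
Lemma \ref{control}, by which one norming functional controls all
the others, depends on a lower estimate for disjoint vectors.

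\end{document}
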